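\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathsf E}
\newcommand{\Prob}{\mathsf P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\RD}{\operatorname{RD}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\cov}{\mathfrak c}
\newcommand{\ind}{\mathbf 1}
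\newcommand{\ii}{\mathrm i}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title[Arbitrary tails and limited independence]{Majorizing measures for canonical processes with arbitrary tails and limited independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $Y_1,\ldots,Y_n$ be integrable random variables and let $T\subset\R^n$ be finite. We determine the expected supremum of $\sum_ix_i(Y_i-\E Y_i)$ over $x\in T$ up to universal constants, assuming only that any $C\log(2|T|)$ of the variables are independent. Neither symmetry nor a tail condition is needed. The answer is given by a rate--distortion integral, by a sequence of measures on $T$, or by one measure on $T$, and the first form also applies to a prescribed law of the index. This extends the characterization of Hu, Wang and Wu for independent symmetric variables with log-concave tails.

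The logarithmic order of independence is optimal. Above it, we prove that $k$-wise independence changes the expected supremum by a relative error $O(k^{-1}\log(k|T|))$, for arbitrary centered integrable vector summands. Our cost contains a count of large coordinates, since for general tails the laws of the increments do not determine the order of the supremum.
\end{abstract}
\maketitle

\section{Introduction}

Let $Y=(Y_1,\ldots,Y_n)$ have integrable coordinates, and let $T\subset\R^n$ be finite and nonempty. We want to compute
\[
 S_Y(T)=\E\max_{x\in T}\ip{x}{Y-\E Y},
\]
up to universal factors, from the set $T$ and the laws of the individual coordinates.

For independent Gaussian variables this is done by the theorem of Fernique and Talagrand \cite{Fernique,Tal87}, and for independent signs by the theorem of Bednorz and Lata\l a \cite{BL}. Hu, Wang and Wu \cite[Theorem~1.1]{HWW} found a majorizing-measure formula which contains both. It has three hypotheses: the coordinates are independent, they are symmetric, and their tails are log-concave.

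Here we drop the last two hypotheses and weaken the first. A family is \emph{$k$-wise independent} if each subfamily with at most $k$ members is independent. We need this only for $k$ of order $\log|T|$.

Two examples in Section~\ref{sec:measures} show what form such a result can take. First, if $\log|T|/k$ is large, then $k$-wise independent signs can have a much larger, or a much smaller, expected supremum than independent signs. Thus no formula in terms of the marginals holds below the logarithmic order. Second, for independent symmetric coordinates, two index sets can have the same increment laws, pair by pair, and expected suprema of different orders. A cost depending only on the law of an increment, as in \cite{HWW}, is therefore insufficient for general tails.

As in \cite{HWW}, we also allow the law of the index to be prescribed. For a finitely supported probability measure $\mu$ put
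\[
 B_Y(\mu)=\sup_{X\sim\mu}\E\ip{X}{Y-\E Y},
\]
where the supremum runs over the couplings of $X$ with $Y$. Then $S_Y(T)$ is the supremum of $B_Y$ over the set $\cP(T)$ of probability measures on $T$. The smallest positive mass of $\mu$ is denoted by $\mu_{\min}$. The letters $c,C$ stand for positive universal constants, and $\asymp$ for equivalence up to such constants.

\subsection{The main theorem}

Adding a constant to $Y_i$ does not affect the process, so we assume that \emph{zero is a median of each $Y_i$}. Let $\chi(r)=\min(1,r^2)$. For $t>0$ and $x,y,z\in\R^n$ set
\[
 D_t(x,y)=\sum_i\E\chi\Bigl(\frac{(x_i-y_i)Y_i}{t}\Bigr),\qquad
 J_t(x,y;z)=\#\{i:(x_i-y_i)z_i>t\}.
\]
The first cost is a truncated second moment. The second counts the coordinates of a configuration $z$ that favor $x$ over $y$ by more than $t$. For $\nu\in\cP(T)$ let
\[
 F_t(x,z,\nu)=-\log\sum_{y\in T}\nu(y)e^{-D_t(x,y)-J_t(x,y;z)}.
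\]

The tails decide which configurations matter. Write $v\preceq z$ if $z_i/v_i\ge1$ whenever $v_i\ne0$, and put
\[
 p_i(u)=\Prob(Y_i/u\ge1)\quad(u\ne0),\qquad p(v)=\prod_{i:v_i\ne0}p_i(v_i).
\]
The \emph{covering cost} of a function $\Phi:\R^n\to[0,\infty)$ is
\[
 \cov(\Phi)=\inf\Bigl\{\sum_vw(v)p(v):\ \Phi(z)\le\sum_{v\preceq z}w(v)\text{ for all }z\in\R^n\Bigr\},
\]
the infimum being over countably supported $w:\R^n\to[0,\infty)$. The covering cost of a constant is that constant. Define
\begin{align*}
 \Gamma(T)&=\inf_{(\nu_j)\in\cP(T)^\Z}\cov\Bigl(\max_{x\in T}\sum_{j\in\Z}2^{-j}F_{2^{-j}}(x,\cdot,\nu_j)\Bigr),\\
 \cM(T)&=\inf_{\nu\in\cP(T)}\cov\Bigl(\max_{x\in T}\int_0^\infty F_t(x,\cdot,\nu)\,dt\Bigr).
\end{align*}
In $\cM(T)$ one measure on $T$ serves all scales and all configurations.

A random vector $Z$ is called \emph{spread} if $\Prob(v\preceq Z)\le p(v)$ for every $v\in\R^n$. For a pair $(X,Z)$ with $X\sim\mu$, let
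\[
 \RD_{X,Z}(t)=\inf_{X'\sim\mu}\bigl\{I(X,Z;X')+\E D_t(X,X')+\E J_t(X,X';Z)\bigr\}.
\]
Here $I$ is mutual information, and $X'$ may be coupled with $(X,Z)$ in any way. Finally,
\[
 \cR(\mu)=\sup_{X\sim\mu,\ Z\text{ spread}}\int_0^\infty\RD_{X,Z}(t)\,dt,\qquad
 \cR(T)=\sup_{\mu\in\cP(T)}\cR(\mu).
\]
All these functionals depend on $Y$ only through its one-dimensional marginals.

\begin{theorem}\label{thm:main}
There is a universal constant $C_0$ with the following property. Let $Y_1,\ldots,Y_n$ be integrable and $k$-wise independent. If $\mu$ is finitely supported and $k\ge C_0\log(2/\mu_{\min})$, then
\begin{equation}\label{eq:main-fixed}
 B_Y(\mu)\asymp\cR(\mu).
\end{equation}
If $k\ge C_0\log(2|T|)$, then
\begin{equation}\label{eq:main-set}
 S_Y(T)\asymp\Gamma(T)\asymp\cM(T)\asymp\cR(T).
\end{equation}
For independent coordinates there is thus no restriction on $\mu$ or $T$.
\end{theorem}

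\subsection{Comparison with independent coordinates}

The effect of limited independence can be estimated much more precisely, and for general summands. Let $T$ be any finite set, and let $V=(V_1,\ldots,V_n)$ consist of centered integrable random vectors in $\R^T$. Write
\[
 S_V=\E\max_{x\in T}\sum_iV_i(x),\qquad B_V(\mu)=\sup_{X\sim\mu}\E\sum_iV_i(X).
\]
Canonical processes correspond to $V_i(x)=x_i(Y_i-\E Y_i)$. Empirical processes are another example. Let $V^*$ have independent components with $V_i^*$ distributed as $V_i$.

\begin{theorem}\label{thm:invariance}
Let $V_1,\ldots,V_n$ be $k$-wise independent. Then
\begin{align*}
 |B_V(\mu)-B_{V^*}(\mu)|&\le C\,\frac{\log(k/\mu_{\min})}{k}\,B_{V^*}(\mu)&&\text{if }k\ge C_0\log(2/\mu_{\min}),\\
 |S_V-S_{V^*}|&\le C\,\frac{\log(k|T|)}{k}\,S_{V^*}&&\text{if }k\ge C_0\log(2|T|).
\end{align*}
\end{theorem}

In particular, the relative error tends to zero as $k/\log(2|T|)\to\infty$, uniformly over all marginal laws. Already for $|T|=2$ it can be as large as $c/k$. We do not know whether $\log(k|T|)$ can be replaced by $\log|T|$; this matters only when $k$ is superpolynomial in $|T|$.

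Suppose now that the $Y_i$ are symmetric and that $N_i(u)=-\log\Prob(|Y_i|\ge u)$ is convex, with the normalization $\sup\{u:N_i(u)\le1\}=1$. Let $b_i=\norm{Y_i}_\infty$. Put $\sigma_i(u)=2u$ on $(0,1)$ and $\sigma_i(u)=2N'_{i,+}(u)$ on $[1,b_i)$, and let
\[
 \Psi_i(r)=\int_0^{b_i}\sigma_i(u)\ind_{\{\sigma_i(u)<r\}}\,du .
\]
Replacing $D_t+J_t$ by $\sum_i\Psi_i(|x_i-y_i|/t)$ in our definitions makes the configuration irrelevant and gives the functionals $\cR^\Psi,\Gamma^\Psi,\cM^\Psi$ of \cite{HWW}.

\begin{corollary}\label{cor:logconcave}
For $k$-wise independent symmetric coordinates with log-concave tails,
\[
 B_Y(\mu)\asymp\cR^\Psi(\mu),\qquad S_Y(T)\asymp\Gamma^\Psi(T)\asymp\cM^\Psi(T)\asymp\cR^\Psi(T),
\]
under the respective conditions on $k$ in Theorem~\ref{thm:main}.
\end{corollary}

For independent coordinates these equivalences are \cite[Theorem~1.1]{HWW}, so the corollary follows from Theorem~\ref{thm:invariance}. For the same reason the Gaussian and Bernoulli theorems hold for $C_0\log(2|T|)$-wise independent Gaussian variables and signs. None of these three earlier theorems enters the proofs of Theorems~\ref{thm:main} and~\ref{thm:invariance}.

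\subsection{Earlier results and proof strategy}

Under growth conditions, canonical processes were characterized by Lata\l a \cite{Latala} and by Lata\l a and Tkocz \cite{LT}. The theorem of \cite{HWW} has been followed by a decomposition theorem \cite{HWW2} and a variational proof \cite{BMM}. The rate--distortion approach to a prescribed index law is due to Liu \cite{Liu} and Liu and Zadik \cite{LZ}. Bednorz \cite{Bednorz} has obtained formulas of the same type for unconditional log-concave vectors. His cost depends on the joint law, and his theorem neither contains ours nor is contained in it.

For general independent symmetric summands, Bednorz and Martynek \cite{BM} split the process into a part controlled by chaining and a part without cancellation; see also \cite[Chapter~11]{TalBook}. Park and Pham \cite{PP} described positive selector and empirical processes by covers. Spread measures and their duality with fractional covers come from \cite{Tal10,FKNP}. In the independent symmetric case these works already reduce $S_Y(T)$ to a chaining problem and a covering problem, and they suggested the form of our cost. Theorem~\ref{thm:main} uses one measure on $T$ in place of a decomposition. It also treats prescribed laws, one-sided suprema without symmetry, and limited independence.

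Limited independence has been studied mainly for Boolean tests. For functions of several halfspaces, the bounds in \cite{GOWZ,KSV} assume regular distributions and an order polynomial in the number of halfspaces. We borrow two ideas from this area. One is to square a low-degree approximation of a partition of unity, as in the work of Bazzi \cite{Bazzi} and Razborov \cite{Razborov}. The other is to treat a product of unimodular factors by polynomial approximation when its total variance is small \cite{GKM}, and by added noise when it is large \cite{HLV}.

Our proof of Theorem~\ref{thm:invariance} starts from the inequality
\[
 \sum_{x,y}q_xq_y\max(\xi_x,\xi_y)\le\max_x\xi_x,
\]
which holds for all \emph{signed} weights with sum one. We take for $q_x$ a low-degree approximation of the event that $x$ is selected. Only two indices then have to be considered at a time. Resampling a fraction $\delta$ of the summands makes the error for each pair exponentially small in $\delta k$, and convexity removes the resampling at a relative cost $O(\delta)$. This is done in Section~\ref{sec:limited}.

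The rest of the proof concerns independent coordinates. Section~\ref{sec:lower} derives the lower bounds for both parts of the cost from the maximum principle in a half-plane. Signed kernels were applied to spread measures by Li \cite{Li}, and we use a signed second moment in the same spirit. Section~\ref{sec:general} proves \eqref{eq:main-fixed} with a version of the clipped codes of \cite{HWW}. Section~\ref{sec:measures} contains the proof of \eqref{eq:main-set} and the examples.

\section{Limited independence and resampling}\label{sec:limited}

In this section we prove Theorem~\ref{thm:invariance}. We first construct polynomial approximations, then compare bounded summands, and finally remove the bound.

For an integrable family $(\xi_x)_{x\in T}$, Kantorovich duality \cite[Theorem~5.10]{Villani} reads
\begin{equation}\label{eq:duality}
 \sup_{X\sim\mu}\E\xi_X=\inf_{a\in\R^T}\Bigl\{\E\max_x(\xi_x-a_x)+\sum_x\mu(x)a_x\Bigr\}.
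\end{equation}
Since the summands are centered, $B_V\ge0$. Mixing a coupling for $\mu'$ with an independent coupling for the remaining mass also gives
\begin{equation}\label{eq:mixing}
 B_V(\mu)\ge\theta B_V(\mu')\qquad\text{whenever }\mu\ge\theta\mu',\ \theta\ge0.
\end{equation}
For $w=(w_1,\ldots,w_n)$ with $w_i\in\R^T$, we write $\Sigma_x(w)=\sum_iw_i(x)$.

\subsection{Functions of low degree}

Fix a product probability measure $P$ with $n$ factors. A law $Q$ is \emph{admissible} if it is $k$-wise independent and has the marginals of $P$. A function has \emph{degree at most $d$} if it is a finite sum of bounded measurable functions, each depending on at most $d$ variables.

A bounded function has an orthogonal Hoeffding expansion $f=\sum_Af_A$ in $L^2(P)$, where $f_A$ depends on $(w_i)_{i\in A}$ and has mean zero in each of these variables. Put $\Pi_df=\sum_{|A|\le d}f_A$, and let $\norm\cdot$ be the norm of $L^2(P)$. Inner products of functions of degree at most $k/2$ are the same under all admissible laws. Hence the seminorm
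\[
 [f]=\sup_{Q\text{ admissible}}\norm{f-\Pi_{k/2}f}_{L^2(Q)}
\]
satisfies
\begin{equation}\label{eq:seminorm}
 [f]\le2\sup_{Q\text{ admissible}}\norm{f-h}_{L^2(Q)}\qquad\text{if }\deg h\le k/2.
\end{equation}

\begin{lemma}\label{lem:degree}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $\eta=\sum_i\eta_i(w_i)$, where the $\eta_i$ are real and centered, $|\eta_i|\le b$, and $\sum_i\E\eta_i^2\le v$. If $\deg g\le j-1$, then $\norm{\eta g}\le(2\sqrt{vj}+bj)\norm g$.
\item There is a universal $C_1\ge10$ such that the following holds for integers $1\le m\le k/C_1$. Let $U=\prod_iU_i(w_i)$ with $|U_i|=1$ and $\sum_i\Var U_i\le m$, and let $\deg g\le m$. Then some $h$ of degree at most $k/2$ satisfies $\norm{Ug-h}_{L^2(Q)}\le4e^{-m}\norm g$ for every admissible $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\E_i$ denote integration in $w_i$, let $\partial_i=1-\E_i$, and put $h=\eta g$. Since $\eta_i$ is centered,
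\[
 \ip h{\eta_ig}=\ip{\partial_ih}{\eta_i\E_ig}+\ip{\eta_i\E_ih}{\partial_ig}+\ip{\partial_ih}{\eta_i\partial_ig}.
\]
For $f=g$ and $f=h$ we have $\norm{\eta_i\E_if}\le\norm{\eta_i}\norm f$ and $\sum_i\norm{\partial_if}^2\le j\norm f^2$. Sum over $i$ and apply Cauchy--Schwarz.

(ii) Constant phases are irrelevant, so assume $\E U_i\ge0$. Write $U_i=e^{\ii\theta_i}$ with $|\theta_i|\le\pi$. Then $\E\theta_i^2\le\frac{\pi^2}2(1-\E U_i)\le5\Var U_i$. Up to a phase, $U=e^{\ii\eta}$ with $\eta$ as in (i), $b=2\pi$ and $v=5m$. If $m\le j\le k/4$ and $\deg f\le j$, then $j$ applications of (i) give $\norm{\eta^jf}\le(19j)^j\norm f$. Let $r=150$. Since $\deg(\eta^jf)\le k/2$, Taylor's formula yields
\[
 \Bigl\|e^{\ii\eta/r}f-\sum_{l<j}\frac{(\ii\eta/r)^l}{l!}f\Bigr\|_{L^2(Q)}
 \le\frac{\norm{\eta^jf}}{r^jj!}\le e^{-j}\norm f.
\]
The approximant has degree at most $2j$. Start from $g$ and repeat this step $r$ times, with $j=m,2m,4m,\ldots$. This is possible for $C_1=2^{r+1}$. All approximants have norm at most $2\norm g$. Multiplication by $e^{\ii\eta/r}$ is an isometry of $L^2(Q)$, so the total error is at most $2\norm g\sum_{l\ge0}e^{-2^lm}\le4e^{-m}\norm g$.
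\end{proof}

\subsection{Bounded summands}

Let $P$ be the law of $V^*$. In this subsection we assume
\begin{equation}\label{eq:bounded}
 \norm{V_i}_\infty\le\tfrac12,\qquad\sum_i\E\norm{V_i}_\infty^2\le\tfrac14,
\end{equation}
where $\norm\cdot_\infty$ is the maximum norm on $\R^T$. Each $w_i$ ranges over the corresponding cube. We also assume $d:=\lfloor k/C_1\rfloor\ge1$.

Fix $0<\delta\le1/2$. Given $w$, form $\widetilde w$ by replacing each $w_i$, independently with probability $\delta$, by a fresh sample from the law of $V_i$. This operation preserves admissibility, and
\begin{equation}\label{eq:noise}
 \E f(\widetilde w)=\sum_A(1-\delta)^{|A|}f_A(w).
\end{equation}
Fix $s\in\{\frac12,1\}$ and $a\in\R^T$, and put
\[
 w^s=(1-s)w+s\widetilde w,\qquad\xi_x=\Sigma_x-a_x,\qquad
 K_{xy}(w)=\E\max\{\xi_x(w^s),\xi_y(w^s)\}.
\]

\begin{lemma}\label{lem:pair}
If $g$ is real and $\deg g\le d$, then
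\[
 [gK_{xy}]\le Cke^{-c\delta k}\norm g,\qquad\norm{gK_{xy}-\Pi_d(gK_{xy})}\le Ck\norm g.
\]
\end{lemma}

\begin{proof}
When $w$ has an admissible law, the pairs $(w_i,\widetilde w_i)$ are $k$-wise independent with fixed marginals. We apply Lemma~\ref{lem:degree} to these pairs and then integrate out $\widetilde w$. This integration increases neither the degree nor the $L^2$ error.

Put $\Delta_i(w_i)=w_i(x)-w_i(y)$, $\Delta=\sum_i\Delta_i$, and $G_\omega(w)=\E e^{\ii\omega\Delta(w^s)}$. The identity
\[
 \max(\alpha,\beta)=\frac{\alpha+\beta}2+\frac1\pi\int_0^\infty\frac{1-\cos\omega(\alpha-\beta)}{\omega^2}\,d\omega
\]
and Minkowski's inequality give
\begin{equation}\label{eq:fourier}
 [gK_{xy}]\le\frac1\pi\int_0^\infty[gG_\omega]\,\frac{d\omega}{\omega^2}.
\end{equation}
Indeed, the seminorm vanishes in degree $d+1$, and $a$ only contributes a phase.

The summands of $\Delta(w^s)$ are centered and bounded by one, and their variances sum to at most one. Expand the exponential to first order and use Lemma~\ref{lem:degree}(i) twice. By \eqref{eq:seminorm},
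\begin{equation}\label{eq:small-omega}
 [gG_\omega]\le Ck^2\omega^2\norm g.
\end{equation}

For a second bound, let $u_i=e^{\ii\omega s\Delta_i(V_i)}$ and $v=\sum_i\Var u_i$. The variable $e^{\ii\omega\Delta_i(V_i^s)}$ has the law of $u_i$ if $s=1$. If $s=1/2$, it is a product of two variables with that law. In both cases its variance is at most $4\Var u_i$. Thus for $v\le d/4$, Lemma~\ref{lem:degree}(ii) gives $[gG_\omega]\le8e^{-d}\norm g$. For $v>d/4$ we have, at every $w$,
\[
 |G_\omega(w)|\le\prod_i(1-\delta+\delta|\E u_i|)\le e^{-\delta v/2}\le e^{-\delta d/8}.
\]
In either case $[gG_\omega]\le8e^{-\delta d/8}\norm g$. Inserting the minimum of this bound and \eqref{eq:small-omega} in \eqref{eq:fourier} proves the first assertion.

Finally, $K_{xy}(w)$ differs from the constant $\max(-a_x,-a_y)$ by at most $\E|\Sigma_x(w^s)|+\E|\Sigma_y(w^s)|$. The second assertion follows from Lemma~\ref{lem:degree}(i).
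\end{proof}

\begin{proposition}\label{prop:bounded}
Under \eqref{eq:bounded}, for every $\mu\in\cP(T)$ and $0<\delta\le1/2$,
\[
 |B_V(\mu)-B_{V^*}(\mu)|\le C\delta B_{V^*}(\mu)+C|T|^2ke^{-c\delta k}.
\]
\end{proposition}

\begin{proof}
Let $\varepsilon=C|T|^2ke^{-c\delta k}$. We first prove that, for any $V,W$ with admissible laws,
\begin{equation}\label{eq:transfer}
 (1-\delta)^2B_V(\mu)\le B_{W^s}(\mu)+\varepsilon.
\end{equation}
For real numbers $q_x,\xi_x$ and $M=\max_x\xi_x$, expanding the square shows that
\begin{equation}\label{eq:square}
 \Bigl(\sum_xq_x\Bigr)^2M-\sum_{x,y}q_xq_y\max(\xi_x,\xi_y)
 =\int_{-\infty}^M\Bigl(\sum_{x:\xi_x\le u}q_x\Bigr)^2du\ge0.
\end{equation}

Couple $X\sim\mu$ with $V$, and form $\widetilde V$ using independent randomness. Let $q_x(\widetilde V)$ be the orthogonal projection of $\ind_{\{X=x\}}$ onto the functions of $\widetilde V$ of degree at most $d$. The function $q_x$ is bounded, since its components are finite linear combinations of conditional probabilities. Put $r_x=\ind_{\{X=x\}}-q_x(\widetilde V)$. Both $q_x$ and $r_x$ have $L^2$ norm at most one. Moreover, $\sum_xq_x=1$ almost surely under every admissible law, and $\sum_xr_x=0$.

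Applying \eqref{eq:square} to $(r_x)$ gives $\sum_{x,y}r_xr_yK_{xy}(\widetilde V)\le0$. Therefore
\begin{equation}\label{eq:tangent}
 K_{XX}(\widetilde V)\le\sum_{x,y}(q_xq_yK_{xy})(\widetilde V)+2\sum_{x,y}r_x\,(q_yK_{xy})(\widetilde V).
\end{equation}
Fix $x,y$ and let $h=\Pi_{k/2}(q_yK_{xy})$. The mean of $q_xh$ is the same under all admissible laws, so
\[
 \bigl|\E(q_xq_yK_{xy})(\widetilde V)-\E(q_xq_yK_{xy})(W)\bigr|\le2[q_yK_{xy}].
\]
Next, $r_x$ is orthogonal to $(\Pi_dh)(\widetilde V)$, and $q_x$ is orthogonal to $h-\Pi_dh$. Conditioning on $(X,V)$ and using \eqref{eq:noise}, we get
\[
 |\E r_xh(\widetilde V)|=\bigl|\E\ind_{\{X=x\}}(h-\Pi_dh)(\widetilde V)\bigr|\le(1-\delta)^d\norm{h-\Pi_dh}.
\]
Replacing $h$ by $q_yK_{xy}$ on the left costs at most $[q_yK_{xy}]$. Lemma~\ref{lem:pair} bounds all these errors. Thus \eqref{eq:tangent}, followed by \eqref{eq:square} for the weights $q_x(W)$, yields
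\[
 \E K_{XX}(\widetilde V)\le\E\sum_{x,y}(q_xq_yK_{xy})(W)+\varepsilon\le\E\max_x\xi_x(W^s)+\varepsilon.
\]
The left side equals $(1-s\delta)(1-\delta)\E\Sigma_X(V)-\sum_x\mu(x)a_x$. Optimizing over the coupling and over $a$ proves \eqref{eq:transfer}.

Write $b=B_{V^*}(\mu)$ and $\theta=(1-\delta)^2$. Resampling preserves the law of $V^*$. Hence \eqref{eq:transfer} with $W=V^*$ and $s=1$ gives
\[
 B_V(\mu)\le(b+\varepsilon)/\theta.
\]
This bound holds for $\widetilde V$ as well. Now apply \eqref{eq:transfer} to the pair $V^*,V$ with $s=1/2$. Since $V^{1/2}=(V+\widetilde V)/2$,
\[
 \theta b-\varepsilon\le B_{V^{1/2}}(\mu)\le\tfrac12B_V(\mu)+\tfrac12B_{\widetilde V}(\mu)
 \le\tfrac12B_V(\mu)+\frac{b+\varepsilon}{2\theta}.
\]
The last two displays prove the proposition.
\end{proof}

\subsection{Integrable summands}

Very large summands are rare, and their contribution is determined by the marginals. To separate them we use the following standard estimate.

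\begin{lemma}\label{lem:first-moment}
If $\eta_i$ are independent centered real variables and $\E|\sum_i\eta_i|\le1$, then $\sum_i\E\min(\eta_i^2,|\eta_i|)\le C$.
\end{lemma}

\begin{proof}
Take independent copies $\eta_i'$. Put $S=\sum_i(\eta_i-\eta_i')$ and $v(\omega)=\sum_i\E(1-\cos\omega(\eta_i-\eta_i'))$. Then $1-e^{-v(\omega)}\le\E(1-\cos\omega S)\le2\omega$. For $\omega\le1/4$ it follows that $v(\omega)\le2\E(1-\cos\omega S)$. Hence
\[
 c\sum_i\E\min\{(\eta_i-\eta_i')^2,|\eta_i-\eta_i'|\}\le\int_0^{1/4}v(\omega)\,\frac{d\omega}{\omega^2}\le\pi\E|S|\le2\pi.
\]
The function $\min(u^2,|u|)$ is within a factor two of a convex function, so Jensen's inequality removes the copies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:invariance}]
Let $L\ge\max(k,2)$ and $k\ge C\log L$. We show that
\begin{equation}\label{eq:L-form}
 |B_V(\mu)-B_{V^*}(\mu)|\le C\,\frac{\log L}k\,B_{V^*}(\mu)\qquad\text{if }\min_{x\in T}\mu(x)\ge1/L.
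\end{equation}
The first assertion follows by restricting $T$ to the support of $\mu$ and taking $L=k/\mu_{\min}$. For the second take $L=k|T|$. Mix an arbitrary law with the uniform law on $T$, giving the latter weight $1/k$. By \eqref{eq:mixing}, this reduces $B_V$ and $B_{V^*}$ by at most a factor $1-1/k$, and \eqref{eq:L-form} applies to the mixture.

In \eqref{eq:L-form} we have $|T|\le L$. Fix $x_0\in T$ and replace $V_i(x)$ by $V_i(x)-V_i(x_0)$, which changes neither functional. Unless all summands now vanish, we may rescale so that $\max_x\E|\Sigma_x(V^*)|=1$. By \eqref{eq:mixing},
\begin{equation}\label{eq:scale}
 1\le2S_{V^*}\le2LB_{V^*}(\mu).
\end{equation}
Let $M_i=\norm{V_i}_\infty$. Lemma~\ref{lem:first-moment} gives $\sum_i\E\min(M_i^2,M_i)\le CL$. With $M=L^6$ and $b_i=\ind_{\{M_i>M\}}$, we obtain
\begin{equation}\label{eq:rare}
 \sum_i\E b_i\le CL/M,\qquad\sum_i\E b_iM_i\le CL,\qquad\sum_i\E(1-b_i)M_i^2\le CLM.
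\end{equation}
Define
\[
 W_i=(1-b_i)V_i+\E b_iV_i,\qquad
 \beta=\sum_i\E b_i\Bigl(\max_xV_i(x)-\sum_x\mu(x)V_i(x)\Bigr)\ge0.
\]
The $W_i$ are centered, and $\beta$ depends only on the marginals. We claim that
\begin{equation}\label{eq:split}
 |B_V(\mu)-B_W(\mu)-\beta|\le CL^{-2}.
\end{equation}

Split each summand according to whether $M_i\le1$, and center the two parts. The variance bound for the first parts and the triangle inequality for the second show that $\E\norm{\Sigma(V)}_\infty$ and $\E\norm{\Sigma(W)}_\infty$ are at most $CL^2$. Given $V_i$, the other summands remain pairwise independent with the same laws. Also $\norm{W_i}_\infty\le CL$ when $b_i=1$. Hence
\[
 \E b_i\norm{\Sigma(W)}_\infty\le CL^2\,\E b_i.
\]
In \eqref{eq:duality} we may assume $\min_xa_x=0$, and then the expected maximum is nonnegative. Comparing with $a=0$, we see that vectors with $\norm a_\infty\le CL^3$ suffice, both for $V$ and for $W$.

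Put $a'=a+\sum_i\E b_iV_i$ and $u=\Sigma(W)-a'$. Then $\norm{a'-a}_\infty\le CL$ and $\Sigma(V)-a=u+\sum_ib_iV_i$. By considering the cases $\sum_ib_i=0$, $\sum_ib_i=1$ and $\sum_ib_i\ge2$, we find
\[
 \Bigl|\max\Bigl(u+\sum_ib_iV_i\Bigr)-\max u-\sum_ib_i\max V_i\Bigr|
 \le2\norm u_\infty\sum_ib_i+2\sum_{i\ne j}b_ib_jM_j,
\]
where the maxima are over $T$. For $\norm a_\infty\le CL^3$, the right side has mean at most $CL^4/M$. Now \eqref{eq:duality} gives \eqref{eq:split}. The same estimate holds for $V^*$ and $W^*$.

By \eqref{eq:rare}, the vectors $W_i/(CM)$ satisfy \eqref{eq:bounded}. Proposition~\ref{prop:bounded} gives
\[
 |B_W(\mu)-B_{W^*}(\mu)|\le C\delta B_{W^*}(\mu)+CL^9e^{-c\delta k}.
\]
Take $\delta=C\log L/k\le1/2$, so that the last term is at most $CL^{-2}$. By \eqref{eq:split}, $B_{W^*}(\mu)\le B_{V^*}(\mu)+CL^{-2}$. By \eqref{eq:scale}, $L^{-2}\le2B_{V^*}(\mu)/k$. Combining these estimates proves \eqref{eq:L-form}.
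\end{proof}

\section{Lower bounds for independent coordinates}\label{sec:lower}

By Theorem~\ref{thm:invariance}, it remains to prove Theorem~\ref{thm:main} for independent coordinates. We assume independence until Section~\ref{sec:examples}; in particular, $Y$ itself is spread. The vector $Y'$ will always be a copy of $Y$ independent of all other variables.

We prove one lower bound for the cost $D_t$ and one for large coordinates. Both come from the following lemma.

\subsection{A maximum principle}

\begin{lemma}\label{lem:analytic}
Let $\rho$ be a probability measure on a finite set, and let $(\xi_\theta)$ be integrable real variables indexed by this set. For each $\theta$ let
\[
 h_\theta(\zeta)=\sum_rc_{\theta,r}e^{\zeta\xi_{\theta,r}}
\]
be a finite sum, where the $c_{\theta,r}$ are bounded real random variables with sum one, and the $\xi_{\theta,r}\le\xi_\theta$ are integrable. Let $\lambda_\theta:(0,\infty)\to\R$ be bounded and measurable, with $\int_0^\infty|\lambda_\theta(\omega)|\omega^{-2}d\omega<\infty$. Suppose that
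\begin{equation}\label{eq:gram}
 \sum_{\theta,\theta'}\rho(\theta)\rho(\theta')e^{\lambda_\theta(\omega)+\lambda_{\theta'}(\omega)}
 \bigl|\E h_\theta(\ii\omega)\overline{h_{\theta'}(\ii\omega)}\bigr|\le1,\qquad\omega>0.
\end{equation}
Then
\[
 \sup_{\Theta\sim\rho}\E\xi_\Theta\ge\sum_\theta\rho(\theta)\Bigl(\E h_\theta'(0)+\frac2\pi\int_0^\infty\lambda_\theta(\omega)\,\frac{d\omega}{\omega^2}\Bigr).
\]
\end{lemma}

\begin{proof}
A bounded analytic function in a half-plane has boundary values almost everywhere and is their Poisson integral \cite[Chapter~I]{Garnett}. For $\operatorname{Re}\zeta>0$ consider the outer function
\[
 b_\theta(\zeta)=\exp\Bigl(\frac2\pi\int_0^\infty\frac{\zeta\lambda_\theta(\omega)}{\zeta^2+\omega^2}\,d\omega\Bigr).
\]
Here $\log|b_\theta|$ is the Poisson integral of $\lambda_\theta(|\omega|)$. Thus $b_\theta$ is bounded, and $|b_\theta(\ii\omega)|=e^{\lambda_\theta(|\omega|)}$ almost everywhere.

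Fix real numbers $a_\theta$, put $M=\max_\theta(\xi_\theta-a_\theta)$, and let
\[
 f(\zeta)=\E\sum_\theta\rho(\theta)b_\theta(\zeta)h_\theta(\zeta)e^{-\zeta(a_\theta+M)}.
\]
All exponents $\xi_{\theta,r}-a_\theta-M$ are nonpositive, so $f$ is bounded and analytic. On the imaginary axis the common factor $e^{-\zeta M}$ has modulus one. Cauchy--Schwarz and \eqref{eq:gram} give $|f(\ii\omega)|\le1$ almost everywhere, and hence $f(s)\le1$ for $s>0$. As $s\downarrow0$, dominated convergence gives
\[
 \frac{f(s)-1}s\longrightarrow\sum_\theta\rho(\theta)\Bigl(\frac2\pi\int_0^\infty\lambda_\theta(\omega)\,\frac{d\omega}{\omega^2}+\E h_\theta'(0)-a_\theta\Bigr)-\E M.
\]
The limit is nonpositive. Apply \eqref{eq:duality}.
\end{proof}

\subsection{The truncated second moment}

We recall three elementary facts. If $\kappa$ is a real function on $T$, then
\begin{equation}\label{eq:gibbs}
 -\log\sum_y\nu(y)e^{-\kappa(y)}=\min_{K\in\cP(T)}\Bigl\{\KL(K\Vert\nu)+\sum_yK(y)\kappa(y)\Bigr\},
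\end{equation}
where $\KL$ is relative entropy. If $U$ has conditional law $K_O$ given $O$, then
\begin{equation}\label{eq:information}
 \E\KL(K_O\Vert\nu)=I(O;U)+\KL(\Law(U)\Vert\nu).
\end{equation}
Finally, $I(O;U_0,\ldots,U_m)\le\sum_jI(O;U_j)$ when the $U_j$ are conditionally independent given $O$.

Let
\[
 \RD^0_\mu(t)=\min_{X,X'\sim\mu}\{I(X;X')+\E D_t(X,X')\}.
\]
For signs, the next estimate is the prescribed-law lower bound in the Bernoulli theorem \cite{LZ,HWW}.

\begin{proposition}\label{prop:second-moment}
For every finitely supported $\mu$, $\int_0^\infty\RD^0_\mu(t)\,dt\le CB_Y(\mu)$.
\end{proposition}

\begin{proof}
For $x,y$ in the support of $\mu$, put
\[
 v_\omega(x,y)=\frac12\sum_i\E\bigl[1-\cos\bigl(\omega(x_i-y_i)(Y_i-Y_i')\bigr)\bigr],\quad
 f_\omega(x)=-\log\sum_y\mu(y)e^{-v_\omega(x,y)}.
\]
Independence gives $|\E e^{\ii\omega\ip{x-y}Y}|\le e^{-v_\omega(x,y)}$. Use Lemma~\ref{lem:analytic} with $\xi_x=\ip x{Y-\E Y}$, $h_x(\zeta)=e^{\zeta\xi_x}$ and $\lambda_x(\omega)=f_\omega(x)/2$. The required boundedness and integrability follow from $0\le f_\omega(x)\le\max_yv_\omega(x,y)$. Condition \eqref{eq:gram} follows from the symmetry of $v_\omega$ and from $2e^{\lambda_x+\lambda_y}\le e^{2\lambda_x}+e^{2\lambda_y}$. Thus, for $X\sim\mu$,
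\begin{equation}\label{eq:oscillating}
 \int_0^\infty\E f_\omega(X)\,\frac{d\omega}{\omega^2}\le\pi B_Y(\mu).
\end{equation}

Fix $t$ and let $\omega_j=2^{-j}/t$ for $j\ge0$. By considering the first $j$ with $2^{-j}|r|\le1$, we see that $\sum_{j\ge0}(1-\cos2^{-j}r)\ge\chi(r)/9$. Since zero is a median, $\Prob(|u-Y_i'|\ge|u|)\ge1/2$ for every $u$. Therefore
\[
 D_t\le36\sum_{j\ge0}v_{\omega_j}.
\]
By \eqref{eq:gibbs} and \eqref{eq:information}, there are variables $U_j$, conditionally independent given $X$, with $I(X;U_j)+\E v_{\omega_j}(X,U_j)\le\E f_{\omega_j}(X)$. Let $X'$ be a conditionally independent copy of $X$ given $U_0,\ldots,U_m$. Each $\sqrt{v_\omega}$ satisfies the triangle inequality, and $(X',U_j)$ has the law of $(X,U_j)$. Hence
\[
 I(X;X')+\sum_{j\le m}\E v_{\omega_j}(X,X')\le4\sum_{j\ge0}\E f_{\omega_j}(X).
\]
A limit point of these couplings as $m\to\infty$ shows that $\RD^0_\mu(t)\le144\sum_{j\ge0}\E f_{2^{-j}/t}(X)$. By \eqref{eq:oscillating}, the integral of the $j$th term over $t$ is at most $2^{-j}\pi B_Y(\mu)$.
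\end{proof}

\subsection{Large coordinates}

Write $Y_i=Q_i(\tau_i)$, where $Q_i$ is nondecreasing and the $\tau_i$ are independent and uniform on $(0,1)$. The disjoint intervals
\[
 [2^{-l-1},2^{-l}),\qquad(1-2^{-l},1-2^{-l-1}],\qquad l\ge1,
\]
are the left and right \emph{cells of level $l$}. A \emph{pattern} is a set $A\subset\{1,\ldots,n\}$ together with cells $(H_i)_{i\in A}$. A random pattern is \emph{thin} if it takes finitely many values and extends each fixed pattern $(H_i')_{i\in A'}$ with probability at most $\prod_{i\in A'}4|H_i'|$. Let $(g)_H$ denote the average of $g$ on $H$. Expanding the product shows that, for a thin pattern and functions $g_i\ge0$ on $(0,1)$,
\begin{equation}\label{eq:thin}
 \E\prod_{i\in A}\bigl(1+(g_i)_{H_i}\bigr)\le\exp\Bigl(4\sum_i\int_0^1g_i\Bigr).
\end{equation}
A \emph{sample} from the pattern is the vector $\widehat Z$ obtained as follows. For $i\in A$, evaluate $Q_i$ at an independently chosen uniform point of $H_i$. For $i\notin A$, put $\widehat Z_i=0$.

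\begin{proposition}\label{prop:jumps}
Let $a_i(x,\cdot)$ be real functions with $a_i(x,0)=0$ and $a_i(x,Y_i)$ integrable. Let $B_a$ be the supremum of $\E\sum_ia_i(X,Y_i)$ over couplings of $X\sim\mu$ with $Y$. For any coupling of $X\sim\mu$ with a thin pattern,
\[
 B_a\ge c\,\E\sum_ia_i(X,\widehat Z_i)_+-C\,\E\sum_ia_i(X,Y_i')_-.
\]
\end{proposition}

\begin{proof}
Let $\rho$ be the joint law of $X$ and the pattern. For $\theta=(x,A,(H_i))$ write $a_i^\pm=a_i(x,Y_i)_\pm$ and $\xi_\theta=\sum_ia_i(x,Y_i)$. Put $w_i=\ind_{H_i}(\tau_i)/|H_i|$ for $i\in A$ and $w_i=0$ otherwise. With $\beta=1/96$, define
\[
 h_\theta(\zeta)=\prod_ie^{-\zeta a_i^-}\bigl(1+\beta w_i(\cosh(\zeta a_i^+)-1)\bigr).
\]
This has the form required in Lemma~\ref{lem:analytic}, and $h_\theta'(0)=-\sum_ia_i^-$.

Fix $\omega>0$ and set
\begin{gather*}
 W_i=\beta w_i(1-\cos\omega a_i^+),\qquad R_i=\ind_{\{\omega a_i^->1/4\}},\qquad\varphi_i=\E W_i\le2\beta,\\
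 \Phi=\sum_i\varphi_i,\qquad\Lambda=\sum_i\E R_i.
\end{gather*}
The variables $W_i,R_i$ are functions of $\tau_i$, and $W_iR_i=0$. In this proof a prime on these quantities refers to a second label $\theta'$. Let $u_i=\exp(\ii\omega((a_i^-)'-a_i^-))$, so that $|u_i-1|\le\frac14+2(R_i+R_i')$. The expectation in \eqref{eq:gram} is the product over $i$ of
\begin{align*}
 \E u_i(1-W_i)(1-W_i')={}&(1-\varphi_i-\varphi_i')\E u_i+\E u_iW_iW_i'\\
 &-\E(u_i-1)(W_i-\varphi_i)-\E(u_i-1)(W_i'-\varphi_i').
\end{align*}
We have
\[
 |\E(u_i-1)(W_i-\varphi_i)|\le\tfrac12\varphi_i+2\E W_iR_i'+2\varphi_i\E(R_i+R_i'),
\]
and the same with the labels exchanged. The modulus of the $i$th factor is therefore at most
\[
 1-\tfrac12(\varphi_i+\varphi_i')+\E(R_i+R_i')+2\E W_iR_i'+2\E W_i'R_i+\E W_iW_i'.
\]
Without its last term this expression is at least $1/2$. Multiplying over $i$, we obtain
\begin{equation}\label{eq:schur}
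 \bigl|\E h_\theta(\ii\omega)\overline{h_{\theta'}(\ii\omega)}\bigr|
 \le e^{-(\Phi+\Phi')/2+\Lambda+\Lambda'}\sqrt{\Omega(\theta,\theta')\Omega(\theta',\theta)},
\end{equation}
where
\[
 \Omega(\theta,\theta')=\prod_{i\in A'}(1+2\E W_iW_i')\,e^{4\E W_i'R_i}.
\]
Since $4\E W_i'R_i\le1$ and $W_i'\le2\beta w_i'$, the $i$th factor of $\Omega$ is at most
\[
 1+\E W_i'(6W_i+8R_i)\le1+2\beta\,(6W_i+8R_i)_{H_i'}.
\]
By \eqref{eq:thin}, $\sum_{\theta'}\rho(\theta')\Omega(\theta,\theta')\le e^{\Phi/2+\Lambda}$.

Take $\lambda_\theta=\Phi/4-2\Lambda$. By \eqref{eq:schur} and Cauchy--Schwarz, the left side of \eqref{eq:gram} is at most
\[
 \sum_{\theta,\theta'}\rho(\theta)\rho(\theta')e^{-\Phi/2-2\Lambda}\Omega(\theta,\theta')\le1.
\]
Finally,
\[
 \frac2\pi\int_0^\infty\Phi\,\frac{d\omega}{\omega^2}=\beta\sum_{i\in A}(a_i^+)_{H_i},\qquad
 \int_0^\infty\Lambda\,\frac{d\omega}{\omega^2}=4\sum_i\E a_i^-.
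\]
Since $\sup_{\Theta\sim\rho}\E\xi_\Theta\le B_a$, Lemma~\ref{lem:analytic} completes the proof.
\end{proof}

\section{General tails}\label{sec:general}

We now prove \eqref{eq:main-fixed}. We approximate the index at the scales $t_j=2^{-j}$ and clip the random increments between consecutive approximations. The clipped increments are controlled by $D_t$, and the positive part of the remainder is comparable to the sum of the costs $tJ_t$. We will use that, for nonincreasing $f\ge0$,
\begin{equation}\label{eq:dyadic}
 \int_0^\infty f(t)\,dt\le\sum_{j\in\Z}t_jf(t_j)\le2\int_0^\infty f(t)\,dt.
\end{equation}

\subsection{Clipping a chain}

Let $\clip_t$ be the projection of $\R$ onto $[-t,t]$. Consider a real sequence $(d_j)_{j\in\Z}$ which is constant for $j\le-m$ and zero for $j\ge m$. Put $\Delta_j=d_j-d_{j+1}$ and
\begin{equation}\label{eq:abalpha}
 a=d_{-m}-\sum_j\clip_{t_j}\Delta_j,\qquad b=\sum_jt_j\chi(\Delta_j/t_j),\qquad
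 \alpha=\sum_jt_j\ind_{\{d_j>t_j\}}.
\end{equation}

\begin{lemma}\label{lem:scalar}
We have $a_+\le4\alpha+32b$ and $\alpha\le4a_++16b$. For two such sequences,
\begin{equation}\label{eq:two-chains}
 |a-a'|\le32(b+b')+4\sum_jt_j\chi\bigl((d_j-d_j')/t_j\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Suppose $t_j\ge8b$. Then $\chi(\Delta_l/t_l)<1$ for $l<j$, so clipping does not change these increments. By Cauchy--Schwarz,
\[
 |a-d_j|=\Bigl|\sum_{l\ge j}\clip_{t_l}\Delta_l\Bigr|\le\sum_{l\ge j}t_l\sqrt{\chi(\Delta_l/t_l)}\le\sqrt{2t_jb}\le t_j/2.
\]
If $a>32b$, choose $t_j\in[a/4,a/2)$. Then $d_j>t_j$, and so $\alpha\ge a/4$. This proves the first bound. The scales below $8b$ contribute at most $16b$ to $\alpha$. Any other contributing scale has $t_j<2a$, which proves the second bound. If $|a-a'|>32(b+b')$, choose $t_j\in[|a-a'|/4,|a-a'|/2)$. Then $|d_j-d_j'|>t_j$, and \eqref{eq:two-chains} follows.
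\end{proof}

Let $(X,Z)$ be a pair with $X\sim\mu\in\cP(T)$. A \emph{chain of length $m$} is a sequence $(U_j)_{j\in\Z}$ of $T$-valued variables of the following form. For $j\le-m$, all $U_j$ equal one variable $U_*\sim\mu$, independent of the rest. For $j\ge m$, $U_j=X$. The other terms are conditionally independent given $(X,Z)$. The cost of the chain is
\[
 \cK=\sum_{j\in\Z}t_j\bigl\{I(X,Z;U_j)+\E D_{t_j}(X,U_j)\bigr\}.
\]
Since $\sum_jt_j\chi(r/t_j)\le4|r|$, the contribution of the indices $|j|\ge m$ tends to zero as $m\to\infty$. If $Z$ is integrable, the same is true of $\sum_jt_j\E J_{t_j}(X,U_j;Z)$.

For $u\in\R$, let $a_i(u),b_i(u),\alpha_i(u)$ be the random quantities \eqref{eq:abalpha} for the sequence $d_j=(X_i-U_{j,i})u$. They vanish at $u=0$, and
\begin{equation}\label{eq:alpha-J}
 \sum_i\alpha_i(z_i)=\sum_jt_jJ_{t_j}(X,U_j;z).
\end{equation}

We need two entropy bounds. Let $O$ take finitely many values, and let $|g_i(o,u)|\le1$. Apply the inequality $\E_Qf\le\KL(Q\Vert P)+\log\E_Pe^f$ conditionally on $O$. Independence and $e^g\le1+g+g^2$ give
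\begin{equation}\label{eq:entropy-signed}
 \Bigl|\E\sum_i\bigl(g_i(O,Y_i)-g_i(O,Y_i')\bigr)\Bigr|\le I(O;Y)+\E\sum_ig_i(O,Y_i')^2.
\end{equation}
If also $g_i\ge0$ and $g_i(o,0)=0$, then
\begin{equation}\label{eq:entropy-positive}
 \E\sum_ig_i(O,Z_i)\le I(O;Z)+8\,\E\sum_ig_i(O,Y_i'),
\end{equation}
both for $Z=Y$ and for a sample $Z$ from a thin pattern. In the latter case use \eqref{eq:thin} and $e^g\le1+2g$.

\begin{lemma}\label{lem:chain}
Let $Z$ be either $Y$ or a sample from a thin pattern. Every chain for $(X,Z)$ satisfies
\[
 \E\sum_ib_i(Z_i)+\E\sum_i|a_i(Y_i')|\le C\cK.
\]
If $Z=Y$, then also $\bigl|\E\ip X{Y-\E Y}-\E\sum_ia_i(Y_i)\bigr|\le C\cK$.
\end{lemma}

\begin{proof}
Let $O_j=(U_j,U_{j+1})$ for $-m\le j<m$. We have
\begin{align*}
 I(O_j;Z)&\le I(X,Z;U_j)+I(X,Z;U_{j+1}),\\
 D_{t_j}(U_j,U_{j+1})&\le2D_{t_j}(X,U_j)+2D_{t_{j+1}}(X,U_{j+1}).
\end{align*}
Consequently,
\begin{equation}\label{eq:edges}
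 \sum_{-m\le j<m}t_j\bigl\{I(O_j;Z)+\E D_{t_j}(U_j,U_{j+1})\bigr\}\le6\cK.
\end{equation}
This bounds $\E\sum_ib_i(Y_i')$. Applying \eqref{eq:entropy-positive} at each scale then bounds $\E\sum_ib_i(Z_i)$. The bound on $\E\sum_i|a_i(Y_i')|$ follows from \eqref{eq:two-chains} with $d'=0$.

For the last assertion, write $\E\ip X{Y-\E Y}=\E\ip{X-U_*}{Y-Y'}$ and
\[
 (X_i-U_{*,i})u=a_i(u)+\sum_j\clip_{t_j}\bigl((U_{j+1,i}-U_{j,i})u\bigr).
\]
Apply \eqref{eq:entropy-signed} to the $j$th clipped term divided by $t_j$, and sum using \eqref{eq:edges}.
\end{proof}

\subsection{The fixed-law estimate}

\begin{proposition}\label{prop:upper}
For every coupling of a $T$-valued variable $X$ with $Y$, and all $\nu_j\in\cP(T)$,
\[
 \E\ip X{Y-\E Y}\le C\,\E\sum_{j\in\Z}t_jF_{t_j}(X,Y,\nu_j).
\]
\end{proposition}

\begin{proof}
For $|j|<m$, draw $U_j$ from the minimizer in \eqref{eq:gibbs} for the measure $\nu_j$ and the cost $D_{t_j}(X,\cdot)+J_{t_j}(X,\cdot\,;Y)$. By \eqref{eq:information},
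\[
 I(X,Y;U_j)+\E D_{t_j}(X,U_j)+\E J_{t_j}(X,U_j;Y)\le\E F_{t_j}(X,Y,\nu_j).
\]
Lemmas~\ref{lem:scalar} and~\ref{lem:chain} give $\E\ip X{Y-\E Y}\le C\cK+4\E\sum_i\alpha_i(Y_i)$. Use \eqref{eq:alpha-J} and let $m\to\infty$.
\end{proof}

\begin{proposition}\label{prop:lower}
For every finitely supported $\mu$, $\cR(\mu)\le CB_Y(\mu)$.
\end{proposition}

\begin{proof}
Let $X\sim\mu$ be coupled with a spread vector $Z$. For $|j|<m$, generate $U_j$ from $X$ alone, using an optimal coupling for $\RD^0_\mu(t_j)$. The cost $\cK$ of this chain does not depend on the vector with which $X$ is coupled. By Proposition~\ref{prop:second-moment} and \eqref{eq:dyadic}, $\limsup_{m\to\infty}\cK\le CB_Y(\mu)$. Every $U_j$ has law $\mu$, so \eqref{eq:dyadic} and \eqref{eq:alpha-J} give
\[
 \int_0^\infty\RD_{X,Z}(t)\,dt\le\cK+\E\sum_i\alpha_i(Z_i).
\]
It remains to bound the last expectation by $C(B_Y(\mu)+\cK)$.

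\smallskip\noindent\emph{From a spread vector to a thin pattern.}
For $u\ne0$ we have $p_i(u)\le1/2$. If $2^{-l}\le p_i(u)<2^{1-l}$, assign to $u$ the cell $H$ of level $l$, on the right when $u>0$ and on the left when $u<0$. Then $p_i(u)<4|H|$, and $Q_i/u\ge1$ on $H$.

The values assigned to a given cell form an interval in one half-line. This interval is contained in an increasing union of sets $\{u:u/v\ge1\}$ with $v$ in the interval. Since $Z$ is spread, the probability that $Z_i$ is assigned the cell $H_i'$ for all $i\in A'$ is at most $\prod_{i\in A'}4|H_i'|$. The same argument shows that almost surely $p_i(Z_i)>0$ whenever $Z_i\ne0$.

Keep the nonzero coordinates of $Z$ whose cells have level at most $l_0$. They define a thin pattern, with index set $A$ and sample $\widehat Z$. The function $\alpha_i$ is nondecreasing as its argument moves away from zero. Hence $\sum_{i\in A}\alpha_i(Z_i)\le\sum_i\alpha_i(\widehat Z_i)$. By monotone convergence as $l_0\to\infty$, it is enough to prove
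\begin{equation}\label{eq:goal}
 \E\sum_i\alpha_i(\widehat Z_i)\le C\bigl(B_Y(\mu)+\cK\bigr).
\end{equation}

\smallskip\noindent\emph{The averaged remainder.}
Put $\bar a_i(x,u)=\E[a_i(u)\mid X=x]$. In any coupling of $X$ with $Y$, the same chain can be generated from $X$. Lemma~\ref{lem:chain} therefore gives
\[
 B_{\bar a}\le B_Y(\mu)+C\cK,\qquad\E\sum_i|\bar a_i(X,Y_i')|\le C\cK.
\]
By Proposition~\ref{prop:jumps},
\begin{equation}\label{eq:averaged}
 \E\sum_i\bar a_i(X,\widehat Z_i)_+\le C\bigl(B_Y(\mu)+\cK\bigr).
\end{equation}

\smallskip\noindent\emph{Removing the average.}
Generate a second chain $(U_j')$ from $X$ in the same way, with independent randomness, and let $a_i'$ be its remainder. By \eqref{eq:entropy-positive} with $O=(U_j,U_j')$,
\[
 \E\sum_i\chi\bigl((U_{j,i}-U_{j,i}')\widehat Z_i/t_j\bigr)\le2I(X;U_j)+32\,\E D_{t_j}(X,U_j).
\]
Jensen's inequality, \eqref{eq:two-chains} and Lemma~\ref{lem:chain} now yield
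\[
 \E\sum_i|a_i(\widehat Z_i)-\bar a_i(X,\widehat Z_i)|\le\E\sum_i|a_i(\widehat Z_i)-a_i'(\widehat Z_i)|\le C\cK.
\]
Together with \eqref{eq:averaged}, the inequality $\alpha\le4a_++16b$ and Lemma~\ref{lem:chain}, this proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:main-fixed}]
By \eqref{eq:gibbs} and \eqref{eq:information},
\begin{equation}\label{eq:F-RD}
 \E F_t(X,Z,\mu)\le\RD_{X,Z}(t)\qquad\text{if }X\sim\mu.
\end{equation}
The vector $Y$ is spread. Thus Proposition~\ref{prop:upper} with $\nu_j=\mu$, together with \eqref{eq:dyadic}, gives $B_Y(\mu)\le C\cR(\mu)$. Proposition~\ref{prop:lower} is the converse. Theorem~\ref{thm:invariance} extends both bounds to $k$-wise independent coordinates.
\end{proof}

\section{Measure formulas and examples}\label{sec:measures}

It remains to pass from $\cR$ to $\Gamma$ and $\cM$. The minimax theorem provides the measure on $T$, and linear programming duality provides the cover. We then give the examples announced in the introduction.

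\subsection{From rate--distortion to one measure}

\begin{proposition}\label{prop:minimax}
For every finite nonempty $T$, $\cM(T)\le2\cR(T)$.
\end{proposition}

\begin{proof}
Fix $m$ and let $G=(\{0\}\cup\{\pm2^r:r\in\Z,\ |r|\le m\})^n$. Consider the polytope of laws of $(X,Z)$ on $T\times G$ such that $\Prob(v\preceq Z)\le p(v)$ for all $v\in G$. Every such $Z$ is spread. Indeed, if a point of $G$ dominates a vector $v$, round the coordinates of $v$ away from zero to the grid. This leaves the event $\{v\preceq Z\}$ unchanged and does not increase $p(v)$.

We have $0\le F_t(x,z,\nu)\le\max_y\{D_t(x,y)+J_t(x,y;z)\}$, and this bound is integrable in $t$. Thus $\E\int_0^\infty F_t(X,Z,\nu)\,dt$ is continuous and convex in $\nu$, and linear in the law of $(X,Z)$. By \eqref{eq:F-RD}, it is at most $\cR(T)$ when $\nu=\Law(X)$. The minimax theorem gives $\nu\in\cP(T)$ such that the function
\[
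 \Phi(z)=\max_{x\in T}\int_0^\infty F_t(x,z,\nu)\,dt
\]
satisfies $\E\Phi(Z)\le\cR(T)$ for every spread $Z$ with values in $G$.

Now maximize $\sum_z\gamma(z)\Phi(z)$ over $\gamma:G\to[0,\infty)$, subject to $\sum_{z\succeq v}\gamma(z)\le p(v)$ for $v\in G$. The constraint at $v=0$ bounds the total mass by one, and any missing mass can be placed at the origin. The maximum is therefore at most $\cR(T)$. The dual program gives $w:G\to[0,\infty)$ with
\[
 \sum_vw(v)p(v)\le\cR(T),\qquad\Phi(z)\le\sum_{v\preceq z}w(v)\quad(z\in G).
\]

For $z\in\R^n$ define $z^\circ\in G$ as follows. If $2^{-m}\le|z_i|<2^{m+1}$, round $z_i$ toward zero to the grid. Otherwise put $z_i^\circ=0$. Then $z^\circ\preceq z$. If $\kappa$ is the $\ell_\infty$ diameter of $T$, we have
\[
 D_t(x,y)+J_t(x,y;z)\le D_{t/2}(x,y)+J_{t/2}(x,y;z^\circ)+\#\{i:z_i^\circ=0,\ \kappa|z_i|>t\}.
\]
It follows that $\Phi(z)\le2\Phi(z^\circ)+\kappa\sum_{i:z_i^\circ=0}|z_i|$. Hence $\Phi$ is covered on all of $\R^n$ by $2w$, together with weights $\kappa2^{r+1}$ at the points $\pm2^re_i$ for $|r|>m$. We conclude that
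\[
 \cM(T)\le2\cR(T)+\kappa\sum_i\sum_{|r|>m}2^{r+1}\Prob(|Y_i|\ge2^r).
\]
By integrability, the last term tends to zero as $m\to\infty$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
For independent coordinates, $\E\Phi(Y)\le\cov(\Phi)$ for every measurable $\Phi\ge0$. Proposition~\ref{prop:upper}, applied to a maximizing index, therefore gives $S_Y(T)\le C\Gamma(T)$. By \eqref{eq:dyadic} and Propositions~\ref{prop:minimax} and~\ref{prop:lower},
\[
 \Gamma(T)\le2\cM(T)\le4\cR(T)\le CS_Y(T).
\]
Theorem~\ref{thm:invariance} extends \eqref{eq:main-set} to $k$-wise independent coordinates.
\end{proof}

\subsection{The order of independence}\label{sec:examples}

The logarithmic order is needed even for signs, and for each of the two inequalities. Below, $\varepsilon$ is a vector of independent uniform signs.

\begin{proposition}
For all integers $k,r\ge1$ and $n=rk$, there are $k$-wise independent uniform signs $Y_1,\ldots,Y_n$ and sets $T_\pm\subset\{-1,1\}^n\cup\{0\}$ such that
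\[
 \frac{S_Y(T_+)}{S_\varepsilon(T_+)}\ge\sqrt{\frac r{2\log(er)}},\qquad
 \frac{S_Y(T_-)}{S_\varepsilon(T_-)}\le4\sqrt{\frac{\log(er)}r}.
\]
\end{proposition}

\begin{proof}
A law on the cube is $k$-wise independent with uniform marginals exactly when $\E\prod_{i\in A}Y_i=0$ for $1\le|A|\le k$. By Carath\'eodory's theorem, some such law has at most $\sum_{j\le k}\binom nj\le M:=(er)^k$ atoms. Let $T_+$ be its support. Then $S_Y(T_+)=n$, whereas $S_\varepsilon(T_+)\le\sqrt{2n\log M}$.

Let $T_-$ consist of the origin and all $x\in\{-1,1\}^n$ with $\max_{y\in T_+}\ip xy\le2\sqrt{n\log M}$. By Hoeffding's inequality, it misses at most a fraction $1/M$ of the cube. Hence $S_\varepsilon(T_-)\ge n/2$, whereas $S_Y(T_-)\le2\sqrt{n\log M}$.
\end{proof}

Here $\log|T_\pm|\le2rk$. Letting $r\to\infty$ shows that the order $\log|T|$ in Theorems~\ref{thm:main} and~\ref{thm:invariance} and in Corollary~\ref{cor:logconcave} cannot be replaced by any $o(\log|T|)$.

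For the rate in Theorem~\ref{thm:invariance}, take $k$ odd and $n=k+1$. Let $Y$ be $\varepsilon$ conditioned on $\prod_i\varepsilon_i=1$; its coordinates are $k$-wise independent. Two summations by parts give
\[
 \Bigl|\E\Bigl|\sum_iY_i\Bigr|-\E\Bigl|\sum_i\varepsilon_i\Bigr|\Bigr|
 =2^{-n}\Bigl|\sum_j(-1)^j\binom nj|n-2j|\Bigr|
 =2^{2-n}\binom{n-2}{n/2-1}\ge\frac c{\sqrt n}.
\]
Since $\E|\sum_i\varepsilon_i|\le\sqrt n$, the relative error for $T=\{0,(1,\ldots,1)\}$ is at least $c/k$.

\subsection{Increment laws and general tails}

Finally, we show that the laws of the increments do not suffice. Fix $m\ge2$, and take sufficiently many independent symmetric variables with values in $\{-1,0,1\}$ and $\Prob(Y_i\ne0)=2^{-m}$. Let $A_1,\ldots,A_m$ be disjoint sets of $2^{m-2}$ coordinates each. Identify another $2^m$ coordinates with $\{0,1\}^m$, and let $A_l'=\{s\in\{0,1\}^m:s_l=1\}$. Put
\[
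 T=\{\ind_{A_l}:l\le m\},\qquad T'=\{\ind_{A_l'}:l\le m\}.
\]
In both sets, the difference of two distinct points has $2^{m-2}$ entries equal to $1$, as many equal to $-1$, and no other nonzero entries. All increments between distinct points of $T$, or of $T'$, thus have the same law.

Nevertheless, $S_Y(T')\le2^m\E|Y_1|=1$. On the other hand, the $m$ variables $\ip{\ind_{A_l}}Y$ are independent and have first absolute moment at most $1/4$. Their common law converges to that of a difference of two independent Poisson variables of mean $1/8$, which is unbounded above. Therefore $S_Y(T)\to\infty$ as $m\to\infty$. No choice of coordinate costs $\Psi_i$ determined by the marginal laws can make the formula of \cite{HWW} valid for all independent symmetric coordinates.

\end{document}
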